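\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\La}{\Lambda}
\newcommand{\Om}{\Omega}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Xb}{\overline{X}}

\title[The Cohn-Vossen inequality for K\"ahler manifolds]{The Cohn-Vossen inequality for K\"ahler manifolds of nonnegative sectional curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Gauss-Bonnet-Chern integral of a complete K\"ahler manifold with nonnegative sectional curvature lies between zero and the Euler characteristic. This settles the K\"ahler case of the higher-dimensional Cohn-Vossen problem, with no assumption on the volume growth or the size of the curvature. We also compute the integral. On a noncompact manifold of positive curvature it equals one, unless the volume growth is Euclidean. The proof uses plurisubharmonic weights of bounded Monge-Amp\`ere mass to compactify the manifold, and then deforms the metric to one of Poincar\'e type.
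\end{abstract}

\maketitle

\section{Introduction}

Let $(X,\omega)$ be a connected complete K\"ahler manifold of complex dimension $n$. Its top Chern form $c_n(\omega)$ is the Gauss-Bonnet-Chern integrand of the underlying Riemannian metric, so its integral is $\chi(X)$ when $X$ is compact. When $X$ is noncompact, $n=1$ and the curvature is nonnegative, Cohn-Vossen \cite{CV} showed that the integral lies between $0$ and $\chi(X)$. Whether this remains true in higher dimensions under nonnegative sectional curvature is a question going back to the work of Cheeger and Gromoll \cite{CG} (cf. \cite{Poor,Yau}).

The answer is affirmative in real dimension four, by Poor \cite{Poor} and Walter \cite{Wal} (see also Greene-Wu \cite{GW}). Their arguments use the pointwise sign of the integrand and of the boundary term of a convex domain. From real dimension six on, positive sectional curvature does not give the integrand a sign \cite{Ger}. Nor does Griffiths positivity of a Hermitian bundle give a sign to its top Chern form \cite{Du}.

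In the K\"ahler setting, most work has concerned a related problem of Yau and Yang \cite{Yang} on powers of the Ricci form. Datar, Pingali and Seshadri proved that $\int_X\Ric(\omega)^n<\infty$ when the sectional curvature is positive \cite{DPS1,DPS3}, and then when the bisectional curvature is positive \cite{DPS4}; see also Yin \cite{Yin}. In those cases it follows that $c_n(\omega)$ is integrable, but no sharp bound results. We obtain the sharp bounds.

\begin{thm}\label{thm:cv}
Let $(X,\omega)$ be a complete K\"ahler $n$-manifold with nonnegative sectional curvature. Then $c_n(\omega)$ is absolutely integrable, and
$$0\le \int_X c_n(\omega)\le\chi(X).$$
\end{thm}

If the Ricci form is nowhere positive definite, then $c_n(\omega)$ vanishes identically. In all other cases there is an exact formula. Liu \cite{L2} proved that a complete K\"ahler manifold with nonnegative bisectional curvature ($BK\geq0$) and Euclidean volume growth has global holomorphic coordinates of minimal polynomial growth. Their growth degrees are real numbers, each at least $1$ (see Theorem \ref{thm:liu}).

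\begin{thm}\label{thm:formula}
In the setting of Theorem \ref{thm:cv}, suppose that $\Ric(\omega)>0$ at some point. Let $d_1,\dots,d_k$, $0\le k\le n$, be the degrees of Liu's coordinates on those de Rham factors of the universal cover that have Euclidean volume growth. Then $\chi(X)>0$ and
$$\int_Xc_n(\omega)=\chi(X)\prod_{i=1}^k\Big(1-\frac1{d_i}\Big).$$
The integral equals $\chi(X)$ if and only if every holomorphic function of polynomial growth on $X$ is constant.
\end{thm}

In particular, if $X$ is noncompact with positive sectional curvature and its volume growth is not Euclidean, then $\int_Xc_n(\omega)=1$.

Without a curvature bound we cannot estimate the Gauss-Bonnet boundary terms directly. We replace them by the following compactification theorem.

\begin{thm}\label{thm:compact}
Let $(X,\omega)$ be a complete, noncompact, simply connected and irreducible K\"ahler manifold with nonnegative sectional curvature, such that $\Ric(\omega)>0$ at some point. Then $X$ is the complement of a simple normal crossing divisor $D=\{\sigma_D=0\}$ in a projective manifold $\Xb$. Let $\omega_0$ be a K\"ahler form on $\Xb$ and $\psi=-\log|\sigma_D|^2\geq1$. The compactification can be chosen so that:
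\begin{enumerate}
\item $\omega_0\le Ce^{C\psi}\omega$ for some constant $C$;
\item either $X$ has Euclidean volume growth, or there are $\tau_j,R_j\to\infty$ such that $\{\psi\le2\tau_j\}\subset B(o,R_j)$ and $\log R_j=o(\tau_j)$, where $o\in X$ is fixed.
\end{enumerate}
\end{thm}

The second ingredient is Proposition \ref{prop:compare}. It says, roughly, that two K\"ahler metrics on $\Xb\setminus D$ have the same total Chern form $c_n$ if their sizes differ only by factors $e^{o(\psi)}$.

The use of plurisubharmonic (psh) weights of finite Monge-Amp\`ere mass, smoothed by the heat flow and inserted in H\"ormander's estimate for the canonical bundle, is due to Datar-Pingali-Seshadri \cite{DPS1}. Our weights solve the homogeneous equation outside a compact set (cf. \cite{Pinch}), and we need to control their growth rate. The embedding in Section \ref{sec:compact} follows the scheme of Mok \cite{Mok84} and Demailly \cite{D85}. For positively curved manifolds, quasi-projectivity was obtained by Chen-Zhu \cite{CZ} assuming bounded curvature and finite Ricci mass, and surfaces were uniformised in \cite{DPS2}. The preprint \cite{OAI} announces that positive bisectional curvature implies $X\cong\CC^n$. We do not use that result.

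\section{Construction of a weight of minimal growth}\label{sec:weight}

We write $dd^c=\sqrt{-1}\partial\bar\partial$, $r=\mathrm{dist}(\cdot,o)$ and $B_R=B(o,R)$. The positive constants $C,c$ may change from line to line and never depend on $R$.

\subsection{Preliminaries} We use the standard estimates for $\Ric\ge0$ (see \cite{Li}): the mean value inequality for subharmonic functions, the weak Harnack inequality for superharmonic functions, the Cheng-Yau gradient estimate and the Li-Yau estimates. Let $P_t$ be the heat semigroup. If $f$ is $1$-Lipschitz, then so is $P_tf$, and $|P_tf-f|\le C\sqrt t$ and $|\Delta P_tf|\le C/\sqrt t$. When $BK\geq0$, the logarithm of the norm of a tuple of holomorphic forms is psh.

\begin{thm}[Ni-Tam \cite{NT}]\label{thm:nt}
Let $X$ be complete and noncompact with $BK\ge0$. Let $w\ge0$ be a continuous psh function of polynomial growth, and let $t>0$.
\begin{enumerate}
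\item $P_tw$ is psh. If $w$ is bounded, then it is constant.
\item If $X$ is simply connected and irreducible and $w$ is nonconstant, then $P_tw$ is strictly psh.
\item If $w$ is smooth, $|dd^cw|$ has polynomial growth and $dd^cw\ge\lambda\omega$ for a continuous function $\lambda\geq0$, then $dd^cP_tw\ge(P_t\lambda)\omega$.
\end{enumerate}
\end{thm}

Part (3) is their tensor maximum principle, applied to $dd^cP_tw-(P_t\lambda')\omega$ for smooth compactly supported $0\le\lambda'\le\lambda$. For (2), they show that the kernel of $dd^cP_tw$ is parallel for small $t$. It is therefore zero, since positive harmonic functions are constant, and (3) covers later times.

\subsection{Extremal functions} Until the end of Section \ref{sec:compact}, $X$ is as in Theorem \ref{thm:compact}. The supremum of the Busemann functions of the rays from $o$ is a convex $1$-Lipschitz exhaustion \cite{CG}. It is psh \cite{GW73}, and by convexity it grows at least linearly. Applying $P_1$ gives a smooth strictly psh function $b$ with
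\begin{equation}\label{eq:b}
cr-C\le b\le r+C,\qquad|\nabla b|+|dd^cb|\le C.
\end{equation}
In particular $X$ is Stein. After adding a constant, $b(o)<1$ and $1$ is a regular value of $b$. Put $K=\{b\le1\}$, $K'=\{b\le2\}$ and $\Om_R=\{b<R\}$. For $R\ge3$, let
$$h_R=\sup\{w \text{ psh on }\Om_R:\ w\le1,\ w|_K\le0\}.$$
By the classical theory of relative extremal functions \cite{BT,Kl}, $h_R$ is continuous and psh, vanishes on $K$, and satisfies $(dd^ch_R)^n=0$ on $\Om_R\setminus K$. Since $(b-1)^+/(R-1)\le h_R\le 1$, it extends to a continuous psh function on $X$, equal to $(b-1)/(R-1)$ outside $\Om_R$. Define
$$\La(R)=\big(\sup\nolimits_KP_1h_R\big)^{-1},\qquad G_R=\La(R)h_R,$$
and set $\La(R)=\La(3)$ for $R<3$.

\begin{lem}\label{lem:green}
\begin{enumerate}
\item $\La$ is nondecreasing and unbounded, with $\La(2R)\le3\La(R)$ and $\La(R)\le C(1+R)$.
\item $0\le G_R\le P_1G_R\le G_R+C$, $\ G_R\le C(1+r^2)$, and $\int_{\Om_R}(dd^cG_R)^n\le C$.
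\item $dd^cP_1G_R\ge c\,\omega$ on $K$.
\end{enumerate}
\end{lem}

\begin{proof}
By extremality, $h_{R'}\le h_R\le3h_{2R}$ for $R'\ge R$. Also $h_R\ge(b-1)^+/(R-1)$ gives $\varepsilon:=1/\La(R)\ge c/R$. This proves (1), except for unboundedness.

The function $m=\max(1,(b-1)/(R-1))$ dominates $h_R$ and is $C/R$-Lipschitz, so $P_1h_R\le m+C/R$. On $\Om_R$, the function $(P_1h_R-\varepsilon)/(1+C/R)$ is thus a competitor for $h_R$. Outside $\Om_R$ we have $h_R=m$. Hence $P_1h_R\le h_R+C\varepsilon$, that is, $P_1G_R\le G_R+C$. Iterate this and use the parabolic Harnack inequality. For an integer $k\ge1+r(x)^2$ we get
$$G_R(x)\le P_kG_R(x)\le CP_{2k}G_R(o)\le Ck.$$
The Monge-Amp\`ere measure of $G_R$ in $\Om_R$ is carried by $K$, so its mass is bounded by the Chern-Levine-Nirenberg inequality. This proves (2).

Any sequence of the $G_R$ now has a subsequence converging in $L^1_{loc}$ to a psh function $G\geq0$. Along it, $P_tG_R\to P_tG$ smoothly on compact sets. The function $G$ vanishes in the interior of $K$, while $\sup_KP_1G=1$. So for small $t$ the continuous psh function $P_tG$ is nonconstant. By Theorem \ref{thm:nt}, $P_1G$ is strictly psh and unbounded. The first fact gives (3) by compactness. The second shows that $\La$ is unbounded, since $G_R\le\La(R)$ on $\Om_R$.
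\end{proof}

By the definition of $h_R$, a psh function $w$ on $\Om_R$ satisfies
\begin{equation}\label{eq:bw}
w\le\sup\nolimits_Kw+k\La(R)\ \text{ on }\Om_R\quad\Longrightarrow\quad w\le\sup\nolimits_Kw+kG_R\ \text{ on }\Om_R.
\end{equation}
Let $\W_k$ be the set of psh functions on $X$ with $w\le k\La(r)+O(1)$, and let $\W=\bigcup_k\W_k$. If $w\in\W$, then $w\le C_w(G_R+1)$ on $\Om_R$ for all $R$. Letting $R\to\infty$ in \eqref{eq:bw} gives
\begin{equation}\label{eq:doubling}
\sup\nolimits_{K'}w\le\sup\nolimits_Kw+Ck\qquad(w\in\W_k).
\end{equation}
Since $\La(a+a')\le3\La(a)+C(1+a')$, the operator $P_t$ sends nonnegative continuous elements of $\W_k$ into $\W_{3k}$, for every $t$.

We shall use Siegel's dimension count. If $V$ is a vector space of holomorphic functions with $\sup_{K'}|f|\le e^k\sup_K|f|$ for all $f\in V$, then
\begin{equation}\label{eq:siegel}
\dim V\le C(k+1)^n.
\end{equation}
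To see this, cover $K$ by finitely many coordinate balls whose doubles lie in $K'$. By the Schwarz lemma, an element of $V$ that vanishes to order greater than $2k$ at all the centres is zero.

\subsection{A global weight} A limit of the $G_R$ need not visibly lie in $\W$. The next lemma is where we use that the Ricci form is positive somewhere.

\begin{lem}\label{lem:weight}
There is a smooth strictly psh function $\phi\in\W$ such that $\phi\geq 0$ and $|dd^c\phi|$ has polynomial growth.
\end{lem}

\begin{proof}
By Lemma \ref{lem:green} and H\"ormander's theorem \cite[Ch. VIII]{Dem}, there are a constant $k_0$ and holomorphic $n$-forms $s_R$ with $|s_R(o)|=1$ and $\int_X|s_R|^2e^{-k_0P_1G_R}\omega^n\le C$. By the mean value inequality, the $s_R$ are uniformly bounded on compact sets and
\begin{equation}\label{eq:sR}
\log|s_R|\le C\La(R)(1+r/R).
\end{equation}
Since $\Ric(\omega)$ is nonnegative and somewhere positive, H\"ormander's theorem also gives square integrable holomorphic sections $\sigma_0,\dots,\sigma_n$ of some power $K_X^{-m}$, such that the $\sigma_i/\sigma_0$ are coordinates near some point. By the mean value inequality, the holomorphic functions $g_{i,R}=\sigma_is_R^m$ also satisfy \eqref{eq:sR}.

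Along a sequence $R\to\infty$ we have $s_R\to s\not\equiv0$. Put $g_i=\sigma_is^m$. Let $P$ be a polynomial of degree at most $k$ in $n+1$ variables. Applying \eqref{eq:bw} to $\log|P(g_R)|$ and passing to the limit gives $\sup_{K'}|P(g)|\le e^{Ck}\sup_K|P(g)|$. By \eqref{eq:siegel}, $P(g)\equiv0$ for some $P\ne0$.

Write $P=\sum_{j\le e}P_j$ in homogeneous parts, with $P_e\neq0$. The ratios of the $\sigma_i$ are algebraically independent, so $P_e(\sigma)\not\equiv0$. After renumbering, $g_0$ is nonconstant. For every $R\geq3$, the holomorphic functions
$$a_{j,R}=P_j(g_R)\,g_{0,R}^{e-j}=P_j(\sigma)\,\sigma_0^{e-j}s_R^{me}$$
satisfy $\sum_ja_{j,R}\,g_0^j=0$. On $B_{5R}$ they are bounded by $M=e^{C\La(R)}$, so there
$$\log^+|g_0|\le\log\big(2M/|a_{e,R}|\big).$$
The right side is nonnegative and superharmonic. The $s_R$ are equicontinuous near $o$, so there is a point $x_1$ near $o$ with $|a_{e,R}(x_1)|\ge c$ for all $R$. By the weak Harnack inequality, the average of the right side over $B(x_1,2R)$ is at most $C\La(R)$. The mean value inequality then gives $\log^+|g_0|\le C\La(R)$ on $B(x_1,R)$.

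Thus $\log(1+|g_0|^2)\in\W$. Take $\phi=P_1\log(1+|g_0|^2)$. It is strictly psh by Theorem \ref{thm:nt}, and $\Delta\phi$ has polynomial growth by the heat kernel estimates.
\end{proof}

Let $A_k$ be the space of holomorphic functions $f$ with $\log|f|\le k\La(r)+O(1)$, and let $A=\bigcup_kA_k$. This algebra has the following properties.
\begin{itemize}
\item $\dim A_k\le C(k+1)^n$, by \eqref{eq:doubling} and \eqref{eq:siegel}.
\item If $f$ is holomorphic and $\int_X|f|^2e^{-w}\omega^n<\infty$ with $w\in\W_k$, then $f\in A_{Ck}$, by the mean value inequality.
\item If $f\in A$ is nonconstant, then $\log|df|\in\W$, by the gradient estimate.
\item $A$ separates points and gives local coordinates at every point, by H\"ormander's theorem with the weights $k\phi$.
\end{itemize}

\section{Proof of Theorem \ref{thm:compact}}\label{sec:compact}

\subsection{The algebraic structure} Fix $f=(f_1,\dots,f_n)$ with $f_i\in A_{k_0}$, such that $J=df_1\wedge\dots\wedge df_n\not\equiv0$. Suppose $g_1/g_0$, with $g_0,g_1\in A_l$, has degree at least $e$ over $\CC(f)$. Then the functions $g_1^jg_0^{e-1-j}f^\alpha$, with $j<e$ and $|\alpha|\le k$, are linearly independent in $A_{kk_0+el}$. Letting $k\to\infty$ bounds $e$. So the fraction field of $A$ is a finite extension of $\CC(f)$.

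Choose a finite tuple $F$ in $A$ that contains $f$ and generates this field. An element of the field that is integral over $\CC[F]$ is holomorphic and lies in $A$. After enlarging $F$ we may therefore assume that $Z=\mathrm{Spec}\,\CC[F]$ is normal. We obtain a holomorphic map $F:X\to Z$, and each element of $A$ is a rational function of $F$.

\begin{lem}\label{lem:ot}
For each $k$ there are $h_1,\dots,h_l\in A$ such that every $w\in\W_k$ satisfies
\begin{equation}\label{eq:star}
e^w|J|^2\le C_w(1+|f|^2)^{n+1}\sum_i|h_i|^2.
\end{equation}
Moreover, for $p=n+1$ there is a nonzero $h_*\in A$ with
\begin{equation}\label{eq:hstar}
\int_X|h_*|^2|J|^{-2p}(1+|f|^2)^{-n-1}\omega^n<\infty.
\end{equation}
\end{lem}

\begin{proof}
The set $Y=\{J\neq0\}$ is Stein, and $f:Y\to\CC^n$ is a local biholomorphism. It pulls Lebesgue measure back to a constant multiple of $|J|^2\omega^n$. Let $x\in Y$ with $w(x)>-\infty$. Apply the Ohsawa-Takegoshi theorem \cite{Oh,D00} to the discrete fibre of $f$ through $x$, with the psh weight $w+\log|J|^2$. It gives a holomorphic function $h$ on $Y$ with $h(x)=1$ and
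$$\int_Y\frac{|h|^2e^{-w}}{(1+|f-f(x)|^2)^{n+1}}\,\omega^n\le\frac{C}{e^{w(x)}|J(x)|^{2}}.$$
The function $h$ is locally square integrable on $X$, so it extends holomorphically. It lies in $A_{k'}$, where $k'$ depends only on $k$. Also
$$\|h\|_{L^2(K)}^2\le C_w(1+|f(x)|^2)^{n+1}e^{-w(x)}|J(x)|^{-2}.$$
If $h_i$ is an $L^2(K)$-orthonormal basis of $A_{k'}$, then $1=|h(x)|^2\le\|h\|^2_{L^2(K)}\sum|h_i(x)|^2$. This gives \eqref{eq:star}. Taking $w=p\log|J|^2$ gives \eqref{eq:hstar}.
\end{proof}

\begin{prop}\label{prop:embed}
After enlarging $F$, it is a biholomorphism of $X$ onto a Zariski open subset of $Z$.
\end{prop}

\begin{proof}
Let $X^\circ$ be the set where $dF$ is injective. Since $Z$ is normal, and so locally irreducible, $F$ is a local biholomorphism from $X^\circ$ to $Z_{reg}$. It is injective on $X^\circ$. Otherwise the elements of $A$, being rational in $F$, would fail to separate two points.

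\emph{Step 1: $F(X^\circ)$ contains a Zariski open set.} Take $h_*$ as in \eqref{eq:hstar}, and $h_i$ as in \eqref{eq:star} for $w=(n-1)p\log|df|^2$. Choose $q\in\CC[Z]\setminus\{0\}$ so that $Z_q=\{q\ne0\}$ is smooth, $f$ gives local coordinates on $Z_q$, and $h_i,h_*,1/h_*$ are regular there. Let $B\Subset Z_q$ be a coordinate ball. Then
$$\int_{F^{-1}(B)}|J|^{-2p}\omega^n<\infty,\qquad|df|^{2p(n-1)}|J|^2\le C\ \text{ on }F^{-1}(B).$$
The first bound forces $J\ne0$ on $F^{-1}(B)$. So $F$ identifies $F^{-1}(Z_q)$ with a nonempty open set $U\subset Z_q$. The Euclidean gradient of $r\circ F^{-1}$ is at most $C|df|^{n-1}/|J|$. Hence
$$\int_{U\cap B}|\nabla(r\circ F^{-1})|^{2p}\,d\lambda\le C\int_{F^{-1}(B)}|df|^{2p(n-1)}|J|^{2-2p}\omega^n<\infty,$$
where $\lambda$ is Lebesgue measure. Extend $\min(r\circ F^{-1},L)$ by the constant $L$ on $B\setminus U$. By completeness $\{r\le L\}$ is compact, so the extension is locally Lipschitz on $B$. Since $2p>2n$, Morrey's inequality bounds its oscillation independently of $L$. Thus $B\subset U$ whenever $B$ meets $U$. As $Z_q$ is connected, $U=Z_q$.

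\emph{Step 2: $F(X^\circ)$ is Zariski open.} Let $D'$ be the union of the components of $\{q=0\}$ that miss $F(X^\circ)$. The inverse of $F|_{X^\circ}$ is defined on $Z_q$ and near a point of each remaining component. Since $X$ is Stein, the Hartogs-Thullen extension theorem extends it to a holomorphic map $Z_{reg}\setminus D'\to X$. The extension is a right inverse of $F$, so it takes values in $X^\circ$. Hence $F(X^\circ)=Z_{reg}\setminus D'$.

\emph{Step 3} (cf. \cite{D85}). Suppose that the analytic set $S=X\setminus X^\circ$ has dimension $m\geq 0$. The Betti numbers of $X$ are finite by the soul theorem, and those of $X^\circ$ are finite by Step 2. The exact sequence of Borel-Moore homology
$$H_{2m+1}(X^\circ)\to H_{2m}(S)\to H_{2m}(X)$$
shows that $S$ has finitely many components of dimension $m$. Add to $F$ elements of $A$ that give coordinates at one point of each such component, and normalise again. This lowers $\dim S$, and Steps 1 and 2 apply to the new map. After at most $n$ repetitions $S$ is empty.
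\end{proof}

By resolution of singularities, $X=\Xb\setminus D$ as in Theorem \ref{thm:compact}. The elements of $A$ are holomorphic and rational, hence regular on $X$, and so are bounded by $Ce^{C\psi}$.

\begin{lem}\label{lem:log}
Every $w\in\W_k$ satisfies $w\le C_k\psi+O(1)$, where $C_k$ depends only on $k$. Moreover $\omega_0\le Ce^{C\psi}\omega$.
\end{lem}

\begin{proof}
Let $u=\log|J|^2$. By \eqref{eq:star}, $w+u\le C_k\psi+O(1)$. Taking $w=0$ shows that $u-C\psi$ extends to a quasi-psh function on $\Xb$. By Skoda's theorem, $e^{-\varepsilon(u-C\psi)}$ is integrable on $\Xb$ for some $\varepsilon>0$. Therefore $e^{\varepsilon w-C_k'\psi}$ is integrable. The sub-mean value property of $e^{\varepsilon w}$, on the coordinate ball of radius $ce^{-\psi(x)}$ about $x$, gives the first claim.

Since $F$ is a regular immersion, the {\L}ojasiewicz inequality gives $\omega_0\le Ce^{C\psi}dd^c|F|^2$. Finally $dd^c|F|^2\le C|dF|^2\omega$, and $\log|dF|\in\W$.
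\end{proof}

\subsection{The size of the sublevel sets} The next lemma uses the bound on the Monge-Amp\`ere mass of $G_R$. The passage from most lines to all lines is in the spirit of Sibony-Wong \cite{SW}.

\begin{lem}\label{lem:sublevel}
There is $c>0$ such that $\{\psi\le c\La(R)\}\subset\Om_R$ for all large $R$.
\end{lem}

\begin{proof}
Let $q\in\CC[Z]\setminus\{0\}$ vanish on $Z\setminus X$. The set $U=\{q\ne0\}\subset X$ is embedded as a closed affine variety by $(F,1/q)$. A generic linear projection $\pi:U\to\CC^n$ is finite and satisfies $1/|q|\le C(1+|\pi|)$. The components of $q\pi$ lie in $\CC[Z]$. Hence $\log\max(|q|^2,|q\pi|^2)$ is continuous on $X$, is bounded below, and belongs to $\W$. After multiplying it by a small constant and adding a constant, we get a psh function $v$ with $0\le v\le G_R/2+C$ on $\Om_R$ for all $R$. Where $|\pi|>1$, the form $dd^cv$ is a fixed positive multiple of $\pi^*dd^c\log|z|^2$.

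Put $a=\La(R)/4$. For large $R$, the function $\max\big(G_R,(G_R+v+a)/2\big)$ equals $G_R$ near $\partial\Om_R$, and equals its second argument on $\{G_R<a\}$. By Stokes' theorem and Lemma \ref{lem:green},
\begin{equation}\label{eq:mixed}
\int_{\{G_R<a\}}dd^cG_R\wedge(dd^cv)^{n-1}\le C\int_{\Om_R}(dd^cG_R)^n\le C.
\end{equation}

Let $u(z)=\sum_{\pi(x)=z}G_R(x)$, counted with multiplicity. This is a nonnegative continuous psh function on $\CC^n$, and $u\le C$ on $\{|z|\le2\}$. For a line $\ell$ through $0$, let $m(\ell)$ be the Riesz mass of $u|_\ell$ on $\{u<a\}$. The part of this mass in the closed unit disc is bounded, by Jensen's formula. The average over $\ell\in\PP^{n-1}$ of the remaining part is bounded, by \eqref{eq:mixed}. So $m(\ell)\le C$ on a set of lines of at least half the total measure.

Fix such a line, and let $E$ be the component of $\ell\cap\{u<a\}$ containing the unit disc. It is simply connected by the maximum principle. Suppose $E\ne\ell$, and let $\delta=\mathrm{dist}(0,\partial E)$. The bounded function $a-u$ vanishes on $\partial E$, so it is the Green potential of the Riesz measure of $u$ in $E$. By Koebe's distortion theorem, for $|x|=1$ the Green function of $E$ is at most $\log^+\frac{\delta+1}{|x-y|}+C$. Averaging over $|x|=1$ gives $a-C\le C\log(\delta+1)$. So, whether or not $E=\ell$, we have $u<a$ on the disc of radius $e^{ca}$ in $\ell$.

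The domain $\{z:\max_{|\zeta|\le1}u(\zeta z)<a\}$ is balanced and pseudoconvex. Suppose it is not $\CC^n$, and let $\mu$ be its Minkowski functional. Then $\log\mu-\log|z|$ is psh relative to the Fubini-Study form on $\PP^{n-1}$. It is nonpositive, and is at most $-ca$ on half of the measure. The supremum of such a function exceeds its mean by at most a dimensional constant. Hence $u<a$ on $\{|z|\le e^{c'a}\}$. It follows that
$$\{x\in U:|\pi(x)|\le e^{c'a}\}\subset\{G_R<a\}\subset\Om_R.$$

Finitely many such sets $U_\alpha=\{q_\alpha\neq0\}$ cover $X$. The {\L}ojasiewicz inequality gives $\max_\alpha|q_\alpha|\ge ce^{-C\psi}$. So at each $x\in X$ we have $|\pi_\alpha(x)|\le Ce^{C\psi(x)}$ for some $\alpha$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:compact}]
Part (1) is in Lemma \ref{lem:log}. If $\La(R)/\log R$ is unbounded as $R\to\infty$, then (2) follows from Lemma \ref{lem:sublevel} and \eqref{eq:b}. Otherwise $A$ contains nonconstant functions of polynomial growth. By a theorem of Liu \cite{L1}, a complete K\"ahler manifold with $BK\ge0$ that carries such a function, and whose universal cover does not split, has Euclidean volume growth.
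\end{proof}

\section{Comparison of Chern integrals}

In this section $X=\Xb\setminus D$ is any complement of a simple normal crossing divisor in a projective manifold, and $\omega_0,\psi$ are as above.

\subsection{Tame metrics} We say that a smooth $(1,1)$-form $\Theta\ge0$ on $X$ has \emph{degree at most $N$} if $\Theta\le N\omega_0+dd^cw$ for some smooth function $w$ on $X$ that is bounded above. The form $dd^c\psi$ extends smoothly to $\Xb$. So it suffices to have $w\le k\psi+O(1)$, at the cost of adding $Ck$ to $N$. If each $\Theta_i$ has degree at most $N_i$, then
\begin{equation}\label{eq:bezout}
\int_X\Theta_1\wedge\dots\wedge\Theta_n\le N_1\cdots N_n\int_{\Xb}\omega_0^n.
\end{equation}
Indeed, $\max(w_i,-L)$ extends to a bounded $N_i\omega_0$-psh function on $\Xb$. The mixed Monge-Amp\`ere mass of these functions equals the right side, and we let $L\to\infty$.

A K\"ahler metric $\omega$ on $X$ is \emph{tame} if $\omega_0\le Ce^{C\psi}\omega$ and there is a form $\Theta$ of finite degree that \emph{bounds the curvature}, meaning that
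$$|\Rm(\xi,\bar\xi,\xi',\bar\xi')|\le\Theta(\xi,\bar\xi)\,|\xi'|^2\quad\text{for all }\xi,\xi'\in T^{1,0}X.$$
If $BK\ge0$, the first condition implies the second. In that case $\Ric(\omega)$ bounds the curvature, and it equals $\Ric(\omega_0)+dd^c\log(\omega_0^n/\omega^n)$.

\begin{lem}\label{lem:sum}
If $\omega,\omega'$ are tame, then so is $\omega_s=\omega+s\omega'$ for $s>0$. Its curvature is bounded by a form $\Theta_s$ whose degree is bounded independently of $s$.
\end{lem}

\begin{proof}
Let $\Theta,\Theta'$ bound the two curvatures, and put $\Theta''=\Theta+\Theta'$. Curvature decreases in holomorphic subbundles. Applied to the diagonal in $TX\oplus TX$, this shows that
$$\Theta''(\xi,\bar\xi)|\xi'|_s^2-\Rm_s(\xi,\bar\xi,\xi',\bar\xi')$$
is a nonnegative Hermitian form in $\xi'$. Such a form is bounded by its trace. So $\Theta_s=(n+1)\Theta''-\Ric(\omega_s)$ bounds the curvature. Now
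$$-\Ric(\omega_s)=-\Ric(\omega)-\Ric(\omega')+\Ric(\omega_0)+dd^c\log\frac{\omega_s^n\,\omega_0^n}{\omega^n\,\omega'^n}.$$
The first two terms add up to at most $n\Theta''$. In an $\omega_0$-unitary frame, the last quotient is $\det(s\omega^{-1}+\omega'^{-1})$. This is at most $C_se^{C\psi}$, with an exponent independent of $s$.
\end{proof}

For real $(1,1)$-forms $\alpha,\beta$, define in a unitary frame of $\omega$
$$Q_\omega(\alpha,\beta)=\sum_{i,j,k,l\in S_n}\mathrm{sgn}(ijkl)\,\alpha_{i_1\bar j_1}\beta_{k_1\bar l_1}\prod_{p=2}^n\Rm_{i_p\bar j_pk_p\bar l_p}\ \omega^n.$$
Up to a dimensional constant, this is the wedge product of $\alpha$ with the derivative of the determinant at the curvature matrix in the direction $\omega^{-1}\beta$. The Bott-Chern variation formula \cite{BC} therefore gives, for $\eta\in C_c^\infty(X)$,
\begin{equation}\label{eq:bc}
\frac d{ds}\int_X\eta\,c_n(\omega+s\omega')=\kappa_n\int_XQ_{\omega+s\omega'}(dd^c\eta,\omega'),
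\end{equation}
where $\kappa_n$ is a dimensional constant. The K\"ahler symmetry $\Rm_{i\bar jk\bar l}=\Rm_{k\bar li\bar j}$ shows that $Q_\omega$ is \emph{symmetric}. This will let us measure either of its arguments by mass and the other pointwise.

\begin{lem}\label{lem:Q}
If $\Theta$ bounds the curvature of $\omega$ and $\pm\alpha\le\alpha'$, then
$$|c_n(\omega)|\le C\,\Theta^n,\qquad|Q_\omega(\alpha,\beta)|=|Q_\omega(\beta,\alpha)|\le C|\beta|_\omega\ \alpha'\wedge\Theta^{n-1},$$
with $C=C(n)$. In particular, $c_n(\omega)$ is absolutely integrable if $\omega$ is tame.
\end{lem}

\begin{proof}
Choose the frame so that $\Theta$ is diagonal, with eigenvalues $\theta_i$. Polarisation gives $|\Rm_{i\bar jk\bar l}|\le C\sqrt{\theta_i\theta_j}$ and $|\alpha_{i\bar j}|^2\le\alpha'_{i\bar i}\alpha'_{j\bar j}$. In each term of $Q_\omega$, both $i$ and $j$ are permutations. So each coefficient is at most $C|\beta|\sum_m\alpha'_{m\bar m}\prod_{p\ne m}\theta_p$. The form $c_n(\omega)$ is a multiple of the same sum with $n$ curvature factors, and each of its coefficients is at most $C\prod_p\theta_p$. Integrability follows from \eqref{eq:bezout}.
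\end{proof}

\subsection{The comparison} Fix a smooth function $\eta:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Let $\psi_1$ be a smooth exhaustion of $X$ with $0\le\psi_1\le C\psi$ and $dd^c\psi_1\ge-C\omega_0$. Given $\tau_j\to\infty$, put
$$\eta_j=\eta(\psi_1/\tau_j),\qquad S_j=\{\tau_j\le\psi_1\le2\tau_j\}.$$

\begin{prop}\label{prop:compare}
Let $\omega,\omega'$ be tame, and let $a>0$ be a continuous function. Suppose that for both $\omega_*=\omega$ and $\omega_*=\omega'$,
\begin{equation}\label{eq:hyp}
\sup_{S_j}\ a\,|dd^c\eta_j|_{\omega_*}\le e^{o(\tau_j)},\qquad\int_{S_j}a^{-1}\,\omega_*\wedge\Theta^{n-1}\le e^{o(\tau_j)}.
\end{equation}
The second bound is required uniformly over $\Theta$ of degree at most $N$, for each $N$. Then $\int_Xc_n(\omega)=\int_Xc_n(\omega')$.
\end{prop}

\begin{proof}
Let $g$ be a smooth convex increasing function with bounded derivative, $g(0)=0$ and $g''\ge1$ on $[1,2]$. Then $\pm dd^c\eta_j\le\gamma_j/\tau_j$, where
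$$\gamma_j=C'\omega_0+C\,dd^c\big(\psi_1+\tau_j\,g(\psi_1/\tau_j)\big)$$
for suitable constants $C,C'$. The degrees of the $\gamma_j$ are bounded.

Put $E_j(s)=\int_X\eta_j\,c_n(\omega_s)$, with $\omega_s=\omega+s\omega'$. Chern forms are scale invariant, so $E_j$ is continuous on $[0,\infty]$ and $E_j(\infty)=\int_X\eta_j\,c_n(\omega')$. We estimate \eqref{eq:bc} in two ways, using Lemmas \ref{lem:sum} and \ref{lem:Q}. Since $\omega'\le\omega_s/s$,
$$|E_j'(s)|\le\frac C{s\tau_j}\int_X\gamma_j\wedge\Theta_s^{n-1}\le\frac C{s\tau_j}.$$
Since $\omega_s\ge\omega$,
$$|E_j'(s)|\le C\int_{S_j}|dd^c\eta_j|_\omega\ \omega'\wedge\Theta_s^{n-1}\le M_j,$$
where $M_j\geq1$ is independent of $s$ and $\log M_j=o(\tau_j)$. Exchanging the two metrics gives the same bound for the derivative of $s\mapsto E_j(1/s)$. Split $(0,\infty)$ at $(M_j\tau_j)^{-1}$ and at $M_j\tau_j$. Then
$$|E_j(\infty)-E_j(0)|\le\frac2{\tau_j}+\frac{C\log(M_j\tau_j)}{\tau_j}\longrightarrow0.$$
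Both Chern forms are integrable, so the proposition follows.
\end{proof}

The mass bounds in \eqref{eq:hyp} will come from the heat flow.

\begin{lem}\label{lem:mass}
Let $\omega$ be complete with $BK\ge0$, and let $w,\lambda$ be as in Theorem \ref{thm:nt}(3). Suppose that $dd^cP_{R^2}w$ and $\Theta$ have degree at most $N$. Then
$$\Big(\int_{B_R}\lambda\,\omega^n\Big)\int_{B_R}\omega\wedge\Theta^{n-1}\le CN^nR^{2n}.$$
\end{lem}

\begin{proof}
By the Li-Yau and Bishop inequalities, the heat kernel at time $R^2$ is at least $cR^{-2n}$ on $B_R\times B_R$. So on $B_R$ we have $dd^cP_{R^2}w\ge cR^{-2n}\big(\int_{B_R}\lambda\,\omega^n\big)\,\omega$. Now apply \eqref{eq:bezout}.
\end{proof}

\section{Proofs of Theorems \ref{thm:cv} and \ref{thm:formula}}

\subsection{Non-Euclidean volume growth}

\begin{prop}\label{prop:collapsed}
If $X$ is as in Theorem \ref{thm:compact} and does not have Euclidean volume growth, then $\int_Xc_n(\omega)=\chi(X)$.
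\end{prop}

\begin{proof}
By Theorem \ref{thm:compact}(1), $\omega$ is tame. Let $\sigma_i$ define the components of $D$, with small Hermitian norms, and let
$$\omega_P=C\omega_0-\sum_idd^c\log(\log|\sigma_i|^2)^2$$
be the Poincar\'e type metric of Carlson and Griffiths. It is complete, dominates $c\,\omega_0$, and has finite volume and bounded curvature \cite{Ko}. Its degree is finite, so it is tame.

In this metric, near $D$, the gradient of $\log\psi$ is bounded above and below and its Hessian is bounded. So the level sets of $\psi$ have bounded second fundamental form, and by the coarea formula their areas tend to zero along a sequence. The Gauss-Bonnet-Chern formula with boundary gives $\int_Xc_n(\omega_P)=\chi(X)$.

Next we compare $\omega$ with $\omega+\omega_P$. By \eqref{eq:b}, $|dd^c\eta(b/R)|_\omega\le C/R$. So \eqref{eq:bc} and Lemmas \ref{lem:sum} and \ref{lem:Q} give
$$\Big|\frac d{ds}\int_X\eta(b/R)\,c_n(\omega+s\omega_P)\Big|\le\frac CR\int_X\omega_P\wedge\Theta_s^{n-1}\le\frac CR.$$
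Integrating over $0\le s\le1$ and letting $R\to\infty$, we get $\int_Xc_n(\omega)=\int_Xc_n(\omega+\omega_P)$.

Finally, apply Proposition \ref{prop:compare} to $\omega+\omega_P$ and $\omega_P$, with $\psi_1=\psi$, $a=1$ and $\tau_j$ from Theorem \ref{thm:compact}(2). We have $\pm dd^c\eta_j\le C\omega_P$, and the mass bound for $\omega_P$ follows from \eqref{eq:bezout}. It remains to bound the mass of $\omega$. Take $\phi$ from Lemma \ref{lem:weight}. All the functions $P_t\phi$ lie in a single $\W_k$, so by Lemma \ref{lem:log} the forms $dd^cP_t\phi$ have bounded degree. Since $\phi$ is strictly psh and $S_j\subset B_{R_j}$, Lemma \ref{lem:mass} gives
$$\int_{S_j}\omega\wedge\Theta^{n-1}\le C_NR_j^{2n}=e^{o(\tau_j)}.$$
Hence $\int_Xc_n(\omega+\omega_P)=\int_Xc_n(\omega_P)$.
\end{proof}

\subsection{Euclidean volume growth} Let $\mathcal O_\delta(X)$ be the space of holomorphic functions that are $O((1+r)^\delta)$. We use the following results of Liu \cite[Theorem 1.1 and Section 6]{L2}; see also \cite[Section 2]{Shi}.

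\begin{thm}[Liu]\label{thm:liu}
Let $X$ be complete with $BK\ge0$ and Euclidean volume growth. There are $d_1,\dots,d_n\ge1$ and $z_i\in\mathcal O_{d_i}(X)$, vanishing at $o$, such that $z:X\to\CC^n$ is a biholomorphism. The monomials $z^\alpha$ with $d\cdot\alpha\le\delta$ form a basis of $\mathcal O_\delta(X)$.

Every tangent cone at infinity is identified with $\CC^n$ by homogeneous holomorphic functions of degrees $d_1,\dots,d_n$. Along rescalings converging to the cone, bases of $\mathcal O_\delta(X)$ that are orthonormal on the rescaled unit balls subconverge, locally uniformly, to orthonormal bases of the polynomials of weighted degree at most $\delta$.
\end{thm}

\begin{prop}\label{prop:euclid}
In this situation $c_n(\omega)$ is absolutely integrable, and $\int_Xc_n(\omega)=\prod_i(1-1/d_i)$.
\end{prop}

\begin{proof}
Put $m=\max d_i$ and $\varrho=\big(\sum_i(1+|z_i|^2)^{m/d_i}\big)^{1/2m}$. Clearly $\varrho\le C(1+r)$. We first show that
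\begin{equation}\label{eq:proper}
\varrho\ge r^{1-o(1)}\quad\text{as }r\to\infty.
\end{equation}
Let $H_R$ be the Gram matrix of the monomials with $d\cdot\alpha\le m$, for the averaged $L^2$ product on $B_R$. By homogeneity on the tangent cones, $\det H_{2R}/\det H_R\to4^{\sum d\cdot\alpha}$. So the Gram matrix of the functions $R^{-d\cdot\alpha}z^\alpha$ has determinant $R^{o(1)}$. Its entries are bounded, so its least eigenvalue is at least $R^{-o(1)}$.

Let $x\in\partial B_R$ with $R$ large. The coordinates of a tangent cone have no common zero on its unit sphere. By compactness, there is $P=\sum c_\alpha z^\alpha\in\mathcal O_m(X)$ of norm one on $B_R$ with $|P(x)-P(o)|\ge c$. Since $|c_\alpha|\le R^{-d\cdot\alpha+o(1)}$, some nonconstant monomial has $|z^\alpha(x)|\ge R^{d\cdot\alpha-o(1)}$. This proves \eqref{eq:proper}.

Take $\Xb=\PP^n$. The gradient estimate gives $|dz_i|\le C(1+r)^{d_i-1}$, so by \eqref{eq:proper} the metric $\omega$ is tame. We compare it with the product metric
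$$\omega'=\sum_i(1+|z_i|^2)^{1/d_i-1}\sqrt{-1}\,dz_i\wedge d\bar z_i.$$
Its $i$-th factor has Ricci form $(1-1/d_i)\,dd^c\log(1+|z_i|^2)$. So $\omega'$ is tame, and $\int_X c_n(\omega')=\prod_i(1-1/d_i)$.

We verify \eqref{eq:hyp} with $\psi_1=\log\varrho$, which is psh, with $a=\varrho^2$, and with any $\tau_j\to\infty$. Write $\beta_R=\sum_iR^{-2d_i}\sqrt{-1}\,dz_i\wedge d\bar z_i$. Direct differentiation gives $\pm dd^c\eta_j\le C\beta_\varrho$. Moreover $\varrho^2\beta_\varrho\le\omega'$ and $\varrho^2\beta_\varrho\le C\varrho^{o(1)}\omega$. This gives the first bound in \eqref{eq:hyp}. For the second, divide $S_j$ into $O(\tau_j)$ dyadic shells in $\varrho$. It then suffices to prove
\begin{equation}\label{eq:quad}
\int_{\{\varrho\le R\}}\omega_*\wedge\Theta^{n-1}\le C_NR^{2+o(1)}.
\end{equation}

On $\{\varrho\le R\}$ we have $|z_i|\le R^{d_i}$. The disc of radius $2R^{d_i}$ in the $i$-th factor of $\omega'$ has area at most $CR^2$. Taking logarithmic potentials in each factor, we see that $\omega'$ agrees on $\{\varrho\le R\}$ with a form of degree at most $CR^2$. So \eqref{eq:quad} holds for $\omega'$.

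For $\omega$, apply Lemma \ref{lem:mass} to $w=\log(1+\sum_iR^{-2d_i}|z_i|^2)$. By \eqref{eq:proper},
$$P_{R^2}w\le C\log(2+r)+O(1)\le C\psi+O(1),$$
with $C$ independent of $R$. So the degree of $dd^cP_{R^2}w$ is bounded. On $B_R$ we have $dd^cw\ge c\beta_R$ and $\beta_R\le CR^{-2}\omega$. The least eigenvalue $\lambda$ of $dd^cw$ therefore satisfies $\lambda\,\omega^n\ge cR^{2n-2}\beta_R^n$ there. By \eqref{eq:proper}, $B_R$ contains $\{\varrho\le R^{1-o(1)}\}$, so $\int_{B_R}\beta_R^n\ge R^{-o(1)}$. Lemma \ref{lem:mass} now gives $\int_{B_R}\omega\wedge\Theta^{n-1}\le C_NR^{2+o(1)}$. Using \eqref{eq:proper} once more gives \eqref{eq:quad}. Proposition \ref{prop:compare} completes the proof.
\end{proof}

\subsection{The general case} We need the sign of the Euler characteristic. The following fact is closely related to the structure theorems in \cite{NT}, and we include a proof.

\begin{lem}\label{lem:soul}
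The soul $S$ of a simply connected complete K\"ahler manifold $X$ with nonnegative sectional curvature is a complex submanifold, possibly a point. Consequently $\chi(X)>0$.
\end{lem}

\begin{proof}
Let $I$ be the complex structure and $\mathcal R$ the Riemann curvature endomorphism. Let $x,y$ be tangent to $S$ and let $\nu$ be normal. Since $S$ is totally geodesic, $\mathcal R(x,y)$ preserves the tangent and normal spaces. By \cite[Theorem 3.1]{CG}, $\mathcal R(x,\nu)x=0$. Polarisation and the Bianchi identity give $\mathcal R(x,y)\nu=2\mathcal R(x,\nu)y$. In particular $\mathcal R(x,\nu)y$ is normal. Therefore
$$0=\langle\mathcal R(x,\nu)Ix,y\rangle=-\langle\mathcal R(x,\nu)y,(Ix)^\perp\rangle=\tfrac12\big\langle\nu,(I\mathcal R(x,y)x)^\perp\big\rangle.$$
So $\mathcal R(x,y)x$ lies in the parallel distribution $TS\cap I(TS)$. By de Rham's theorem, the orthogonal complement of this distribution is tangent to a factor of $S$, and that factor is flat. It is also compact and simply connected, so it is a point.

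Thus $S$ is a compact simply connected K\"ahler manifold with $BK\ge0$. By Mok \cite{Mok88}, it is a point or is biholomorphic to a Hermitian symmetric space of compact type. Hence $\chi(X)=\chi(S)>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:formula}]
The universal cover $\widetilde X$ has no flat factor, so $\pi_1(X)$ is finite \cite{CG}. Both the integral and the Euler characteristic are multiplied by $|\pi_1(X)|$ on passing to $\widetilde X$. Taking elementary symmetric functions over the fibres shows that $X$ has a nonconstant holomorphic function of polynomial growth if and only if $\widetilde X$ has one. So we may assume that $X$ is simply connected, and then $\chi(X)>0$ by Lemma \ref{lem:soul}.

Each de Rham factor of $X$ has positive Ricci curvature at some point. The top Chern form of $X$ is the product of those of the factors. A compact factor contributes its Euler characteristic to the integral. So does a noncompact factor without Euclidean volume growth, by Proposition \ref{prop:collapsed}. Each remaining factor has Euler characteristic one and contributes its own product of terms $1-1/d_i$, by Proposition \ref{prop:euclid}. This proves absolute integrability and the formula.

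The integral equals $\chi(X)$ exactly when $k=0$. By Theorem \ref{thm:liu} and \cite{L1}, this happens exactly when no factor has a nonconstant holomorphic function of polynomial growth, which is equivalent to the same statement for $X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cv}]
If $\Ric(\omega)>0$ at some point, apply Theorem \ref{thm:formula} and recall that $d_i\ge1$. Otherwise $\Ric(\omega)^n\equiv0$, so $c_n(\omega)\equiv0$ by the pointwise bound in Lemma \ref{lem:Q}. It remains to see that $\chi(X)\ge0$. If $\pi_1(X)$ is finite, this follows from Lemma \ref{lem:soul} applied to $\widetilde X$. If it is infinite, a finite cover of the soul is diffeomorphic to a product with a torus \cite{CG}, and $\chi(X)=0$.
\end{proof}

\begin{rem}
The sectional curvature enters only through the exhaustion \eqref{eq:b} and the topological results of \cite{CG}. We do not know how to prove Theorem \ref{thm:compact}(2) assuming only $BK\ge0$, so Theorem \ref{thm:cv} is not established here under that weaker hypothesis. The method also says nothing about metrics that are not K\"ahler.
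\end{rem}

\end{document}
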